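\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[matrix,arrow]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{ctheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
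\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Nod}{\mathrm{Nod}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Sus}{\Sigma^\infty_+}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Semisimple field theories over a ring spectrum]{The Givental-Teleman classification over a ring spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify semisimple field theories on nodal curves at chain level, with coefficients in an arbitrary commutative ring spectrum. Such a theory amounts to finitely many maps out of the Madsen-Tillmann spectrum, together with a propagator. The proof builds all nodal curves from smooth ones by filling the circle of annuli with the disc of nodal annuli. As an application, the stable cohomology classes of $\cM_g$ extend to the Deligne-Mumford compactification when $2$ is invertible in the coefficients, whereas one class modulo $2$ does not.
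\end{abstract}

\maketitle

{\tiny
\tableofcontents
}

\section{Introduction}

A two-dimensional field theory attaches a state space $A$ to the circle and a multilinear operation on $A$ to every surface with boundary, in such a way that gluing becomes composition. If the surfaces are allowed to move in families, the operations become cohomology classes on moduli spaces.

The best known examples are the cohomological field theories (CohFTs) of Kontsevich and Manin~\cite{KM}, whose classes live on the Deligne-Mumford stacks $\Mbar_{g,n}$. Gromov-Witten invariants, Witten's $r$-spin classes and the Chern characters of Verlinde bundles all have this form. The degree zero part of a theory turns $A$ into a commutative Frobenius algebra. The theory is called semisimple if this algebra is a product of copies of the ground ring. Building on a formula of Givental~\cite{Giv}, Teleman obtained the following classification.

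\begin{ctheorem}[Teleman~\cite{Tel}]
A semisimple CohFT with flat unit over $\C$ is obtained from its degree zero part by the action of an element of the Givental group.
\end{ctheorem}

Teleman works with a larger class of theories, defined on families of nodal curves, and his answer has two parts. On smooth curves the theory is a sum of rank one theories of the form $\exp(\sum a_j\kappa_j)$. Its extension to nodal curves is recorded by the value at a node. This is a power series in the two $\psi$-classes of the node, whose restriction to $\psi+\psi'=0$ is prescribed by the smooth theory.

We prove a classification of this kind with no restriction on the coefficients, and at the level of chains rather than cohomology.

Let $\Nod$ be the symmetric monoidal $\infty$-category whose objects are finite unions of circles and whose morphisms are nodal Riemann surfaces with parametrized boundary. Let $\Cob$ be its analogue for smooth surfaces. See~\S\ref{sec:categories}. Let $R$ be an $E_\infty$-ring spectrum. A \emph{nodal field theory over $R$} is a symmetric monoidal functor $Z:\Nod\to\Mod_R$, and a \emph{smooth field theory} is such a functor on $\Cob$. The pair of pants makes $A=Z(S^1)$ an algebra. Given a finite set $I$, we call $Z$ \emph{semisimple with labels in $I$} if it is equipped with orthogonal idempotents $e_i\in\pi_0A$, $i\in I$, of sum $1$, such that each map $e_i:R\to e_iA$ is an equivalence. Write $\mathrm{SS}_I(R)$ for the space of semisimple nodal field theories with labels in $I$.

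The answer involves the following objects.
\begin{itemize}
\item The connective cover $\MM$ of the Madsen-Tillmann spectrum $MTSO(2)$, and the spectrum of units $\gl R$. A map $\zeta:\MM\to\gl R$ assigns to each oriented surface bundle with closed fiber an invertible $R$-valued function on its base.
\item The group $G=(S^1\times S^1)\rtimes\Z/2$ of symmetries of a node $zw=0$, and the subgroup $O(2)$ which also preserves its smoothings $zw=\tau$. Both act on the module of matrices $R^{I\times I}$ through transposition.
\end{itemize}
We write $\zeta(S^2):BO(2)\to\Omega^\infty R$ for the value of $\zeta$ on the sphere bundle given by $O(2)\subset SO(3)$.

\begin{theorem}\label{thm:main}
For every $E_\infty$-ring $R$ and every finite set $I$ there is a homotopy pullback square
$$
\xymatrix{
\mathrm{SS}_I(R)\ar[r]^-{P}\ar[d]_{(\zeta_i)} & \Omega^\infty(R^{I\times I})^{hG}\ar[d]\\
\Map(\MM,\gl R)^I\ar[r] & \Omega^\infty(R^{I\times I})^{hO(2)}.
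}
$$
The bottom map sends $(\zeta_i)$ to the diagonal matrix with entries $\zeta_i(S^2)$, and the right map is restriction. The \emph{propagator} $P$ is the value of the theory on the nodal annulus.
\end{theorem}

The theorem applies to the integers, to finite fields, to $K$-theory, to complex cobordism and to the sphere spectrum. Its consequences for stable curves are as follows. The terms are defined in~\S\ref{sec:cohft}.

\begin{corollary}\label{cor:cohft}
\begin{enumerate}
\item The classes in $R^0(\Mbar_{g,n})$ of a semisimple Deligne-Mumford field theory over $R$ are determined, for all $g$ and $n$, by the data $(\zeta_i)$ and $P$.
\item Every Givental datum over $R$ defines a CohFT with values in $R^0(\Mbar_{g,n})$.
\end{enumerate}
\end{corollary}

In characteristic zero we find exactly Teleman's parameters, and a chain level theory is determined by its cohomology classes (Proposition~\ref{prop:rational}). In general there are two new phenomena. Semisimple theories carry all the stable cohomology of mapping class groups, torsion included, and not only the $\kappa$-classes. Moreover, at the prime $2$, a semisimple smooth theory need not extend to nodal curves. Both are visible in the next statement, where cohomology is that of stacks.

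\begin{corollary}\label{cor:stable}
\begin{enumerate}
\item Let $\Lambda$ be a $\Z[\frac12]$-module and $g\ge2$. The restriction $H^d(\Mbar_g;\Lambda)\to H^d(\cM_g;\Lambda)$ is split surjective for $d\le(2g-2)/3$.
\item If $g$ is a positive multiple of $8$, the restriction $H^3(\Mbar_g;\F_2)\to H^3(\cM_g;\F_2)$ is not surjective.
\end{enumerate}
\end{corollary}

{\bf Motivation, earlier work and state of the art.}
Curve counts are now available with coefficients in $\Z$~\cite{BX} and in complex oriented cohomology theories~\cite{AMS}, and chain level field theories are being constructed from them~\cite{HH}. This raises the question of what remains of Teleman's theorem in such settings. His proof is tied to characteristic zero. It describes the stable cohomology of mapping class groups by $\kappa$-classes, and it reconstructs a class from its restrictions to finite covers of the boundary strata. Both steps fail modulo $p$, see~\cite{Gal} and~\cite{EG}.

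The later work known to us also stays in characteristic zero. Dotsenko, Shadrin, Vaintrob and Vallette~\cite{DSVV} develop the deformation theory of homotopy CohFTs. Borot, Ragni and Rossi~\cite{BRR} prove an analogue of Teleman's theorem for F-CohFTs on curves of compact type. We know of no previous classification with integral or spectral coefficients, nor at chain level.

The idea that replaces Teleman's induction over strata comes from Oancea and Vaintrob~\cite{OV}. They observe that the space of annuli, which is homotopy equivalent to a circle, becomes contractible once nodal annuli are added. They then show that this single filling generates the tree-like Deligne-Mumford operad, as a homotopy pushout of the operad of smooth surfaces. Their theorem extends the genus zero result of Drummond-Cole~\cite{DC}, and was extended in turn by Tu~\cite{Tu} and Deshmukh~\cite{Des}. Our Nodal Extension Theorem~\ref{thm:extension} is a member of this family. We need it for all nodal curves, closed and unstable ones included, and we give a direct proof.

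The rank one case has further antecedents. Invertible smooth theories are classified by the theorem of Galatius, Madsen, Tillmann and Weiss~\cite{GMTW}, see also~\cite{Ng,SP}. Eliashberg and Galatius~\cite{ElG} announced a version of the Madsen-Weiss theorem for nodal curves, and the rank one case of Theorem~\ref{thm:main} is close to it in spirit. Our Splitting Theorem~\ref{thm:splitting} is a homotopy coherent form of the direct sum decomposition of topological field theories~\cite{Saw}.

{\bf Sketch of the proof.}
Every object of $\Cob$ is dualizable. For this reason, any extra structure on a smooth theory which consists of extra operations is classified by a commutative algebra in the category $\Fun(\Cob,\Sp)$. We compute two such algebras.

The first one classifies extensions to nodal curves. We show that it is obtained from the unit by attaching one cell, namely the $G$-equivariant disc of annuli $\{zw=\tau\}$. Indeed, the $k$-th symmetric power of this cell is a tubular neighborhood of the curves with $k$ nodes. Thus a nodal theory is a smooth theory together with a propagator.

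The second one classifies decompositions of $1\in\pi_0A$ into idempotents. It is described by surfaces with embedded discs labeled by idempotents. Up to homotopy, all that remains of the discs is one label on each connected component. Thus a smooth theory with idempotents is a list of smooth theories. In the semisimple case these are invertible, and \cite{GMTW} applies.

{\bf Scope.}
Theorem~\ref{thm:main} describes the whole space of semisimple nodal theories. For theories which factor through stabilization we prove Corollary~\ref{cor:cohft}, but we do not describe the space of such factorizations. We also do not claim that the curve counts mentioned above have been shown to define nodal field theories.

{\bf Structure of the paper.}
We collect the categorical tools in~\S\ref{sec:algebra}. The Nodal Extension Theorem is proved in~\S\ref{sec:surfaces} and the Splitting Theorem in~\S\ref{sec:splitting}. These two sections hold for arbitrary theories, and they can be read in either order. Theorem~\ref{thm:main} and its corollaries are proved in~\S\ref{sec:proof}.

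\section{Field theories and commutative algebras}\label{sec:algebra}

We use the language of $\infty$-categories as in~\cite{HA}. Throughout, $\cC$ is a stable presentably symmetric monoidal $\infty$-category, for example $\Mod_R$. We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $\bS$ for the sphere spectrum. A \emph{theory} on a symmetric monoidal $\infty$-category $\cA$ is a symmetric monoidal functor $\cA\to\cC$.

\subsection{A reminder on Day convolution}
For small $\cA$, the category $\cU(\cA)=\Fun(\cA,\Sp)$ is symmetric monoidal under Day convolution. We use the following properties, see~\cite{Gl} and~\cite[\S2.2.6, \S4.8.1]{HA}.
\begin{itemize}
\item $\Sus\cA(a,-)\otimes\Sus\cA(b,-)\simeq\Sus\cA(a\otimes b,-)$, and the unit is $\Sus\cA(\one,-)$.
\item Commutative algebras in $\cU(\cA)$ are lax symmetric monoidal functors $\cA\to\Sp$.
\item Left Kan extension along a symmetric monoidal functor is symmetric monoidal.
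\end{itemize}

Suppose now that $\cA$ is \emph{rigid}, meaning that all its objects are dualizable. Duality identifies $\cU(\cA)$ with the category of presheaves of spectra on $\cA$. The Yoneda image of $a$ is $y_a=\Sus\cA(a^\vee,-)$, and
\begin{equation}\label{eq:yoneda}
X(a)\simeq\map(\one,y_a\otimes X)\qquad\text{for } X\in\cU(\cA).
\end{equation}
A theory $Z$ on $\cA$ is the same as a colimit preserving symmetric monoidal functor $\cU(\cA)\to\cC$. The right adjoint of this functor sends $\one$ to the commutative algebra
$$
Z^\flat=\map(\one,Z(-))\in\CAlg(\cU(\cA)).
$$

\subsection{Extending a theory}

\begin{lemma}\label{lem:extend}
Let $\cA$ be rigid.
\begin{enumerate}
\item Let $\cO\in\CAlg(\cU(\cA))$. A colimit preserving symmetric monoidal functor $\Mod_\cO(\cU(\cA))\to\cC$ is the same as a theory $Z$ on $\cA$ together with a map of commutative algebras $\cO\to Z^\flat$.
\item Let $f:\cA\to\cB$ be symmetric monoidal and essentially surjective, and put $\cO_\cB=\Sus\cB(\one,f(-))$. Then $\cU(\cB)\simeq\Mod_{\cO_\cB}(\cU(\cA))$. In particular, the space of extensions of a theory $Z$ along $f$ is $\Map_{\CAlg}(\cO_\cB,Z^\flat)$.
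\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the universal property of module categories~\cite[\S4.8.5]{HA}.

For (2) we use~\cite[Proposition~5.29]{MNN}. It states that a symmetric monoidal left adjoint between stable presentably symmetric monoidal categories is extension of scalars, provided its right adjoint preserves colimits, is conservative and satisfies the projection formula. Here the right adjoint is restriction along $f$, and it sends $\one$ to $\cO_\cB$. It preserves colimits, and it is conservative because $f$ is essentially surjective. The projection formula holds for dualizable objects, and these generate $\cU(\cA)$ under colimits.
\end{proof}

\subsection{Idempotents}
Call an $E_\infty$-ring $B$ \emph{split} if it is flat over $\bS$ and $\pi_0B\cong\Z^N$ as a ring, for some $N$. Such a ring is \'etale over $\bS$.

\begin{lemma}\label{lem:etale}
Let $B$ be split.
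\begin{enumerate}
\item Let $C$ be an $E_\infty$-ring or a framed $E_2$-ring. The space of maps $B\to C$ of the same type is discrete, and equal to the set of ring homomorphisms $\pi_0B\to\pi_0C$.
\item Let $X$ be a space with finitely many components. In $E_\infty$-rings, the natural map $X\otimes B\to B^{\otimes\pi_0X}$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
For $E_2$-rings and $E_\infty$-rings, (1) is the rigidity of \'etale algebras~\cite[\S7.5.4]{HA}. Maps of framed $E_2$-rings are the homotopy fixed points of $SO(2)$ acting on maps of $E_2$-rings. On a discrete space this changes nothing.

For (2), the ring $X\otimes B$ corepresents $C\mapsto\Map(X,\Map(B,C))$. By (1) this depends only on $\pi_0X$.
\end{proof}

\section{Categories based on Riemann surfaces with boundary}\label{sec:surfaces}

\subsection{The category of framed nodal surfaces}\label{sec:categories}

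Let $a$ and $b$ be finite disjoint unions of oriented circles of length one.

\begin{definition}
A \emph{framed nodal surface} from $a$ to $b$ is a compact nodal Riemann surface whose boundary avoids the nodes, together with analytic parametrizations of its incoming boundary by $a$ and of its outgoing boundary by $b$. It may be disconnected, it may have closed components, and it need not be stable.
\end{definition}

We consider families over smooth manifolds, given near each node by $zw=f(t)$ for a smooth function $f$ on the base. They form a stack, and $\Nod(a,b)$ denotes its homotopy type. The homotopy type of a stack is the colimit of the manifolds mapping to it.

Analytically parametrized boundaries can be glued, as in~\cite[\S3]{OV}. Gluing is associative and compatible with disjoint union, and annuli are units up to homotopy. Since such units can be rectified in an essentially unique way~\cite{Har}, we obtain a symmetric monoidal $\infty$-category $\Nod$.

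The surfaces without nodes define in the same way a category $\Cob$, with a functor $\Cob\to\Nod$. The space of complex structures on a surface is contractible, so $\Cob$ is the usual oriented cobordism category. That is, $\Cob(a,b)$ is the disjoint union of the spaces $B\mathrm{Diff}_\partial(\Sigma)$ over all cobordisms $\Sigma$ from $a$ to $b$. It is rigid, and we abbreviate $\cU=\cU(\Cob)$.

Write $\Nod_{\le k}(a,b)$ for the homotopy type of the open substack of surfaces with at most $k$ nodes. Numbers of nodes add under gluing and under disjoint union.

Let $\fM(a,b)$ be the stack of closed nodal curves, possibly disconnected, with distinct smooth marked points indexed by the circles of $a\sqcup b$ and with a real tangent ray at each marked point. It is a torus bundle over the complex analytic stack of marked nodal curves, so it is a smooth stack which is locally of finite dimension. Let $\fM_{\le k}$ be the locus with at most $k$ nodes and $\fM_k$ the locus with exactly $k$ nodes. By the deformation theory of nodal curves, $\fM_k$ is a smooth closed substack of $\fM_{\le k}$, and the smoothing parameters of the nodes are normal coordinates along it.

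\begin{lemma}\label{lem:cap}
Gluing standard discs to the boundary gives homotopy equivalences $\Nod_{\le k}(a,b)\to\fM_{\le k}(a,b)$ for $0\le k\le\infty$.
\end{lemma}

\begin{proof}
Fix a family of marked curves over a manifold. A lift of this family is a choice of disjoint closed holomorphic discs in the smooth locus, centered at the marked points and compatible with the rays.

Germs of fiberwise holomorphic coordinates which vanish at a marked point and are compatible with its ray exist locally on the base. They form a convex set, so they can be patched by a partition of unity. Such germs give a lift as soon as the radii are small enough, and shrinking the discs deforms any lift to one with small radii. Hence a lift given near a closed subset of the base extends, after a deformation, to the whole base.

It follows that the map becomes a homotopy equivalence after base change to any manifold. Taking the colimit over manifolds gives the claim.
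\end{proof}

\begin{lemma}\label{lem:thom}
Let $X$ be a smooth stack and $X_0$ a smooth closed substack with normal bundle $\nu$. The homotopy cofiber of $X\setminus X_0\to X$ is the Thom space of $\nu$. This identification is natural for maps transverse to $X_0$.
\end{lemma}

\begin{proof}
For manifolds, deformation to the normal bundle gives a zigzag of equivalences which is functorial for transverse maps. Present $X$ by the nerve of a Lie groupoid. The preimages of $X_0$ are submanifolds to which all simplicial structure maps are transverse. Apply the zigzag in each degree and take the realization. For naturality, choose compatible atlases of the source and the target.
\end{proof}

\subsection{Nodal annuli and propagators}
Let $D=\{\tau\in\C:|\tau|<1\}$ and $D^\times=D\setminus\{0\}$. For $\tau\in D$ put
$$
N_\tau=\{(z,w)\in\C^2\,:\,zw=\tau,\ |z|\le1,\ |w|\le1\}.
$$
We regard $N_\tau$ as a framed nodal surface from $\emptyset$ to $x=S^1\sqcup S^1$, with boundary parametrized by $z$ and $w$. It is an annulus for $\tau\neq0$, and $N_0$ is the nodal annulus.

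The group $G$ of oriented isometries of $x$ acts on this family. A pair of rotations $(\alpha,\beta)$ sends $\tau$ to $\alpha\beta\tau$, and the exchange of $z$ and $w$ fixes $\tau$. The stabilizer of a point of $D^\times$ is $O(2)$. Equivariantly, $D^\times\simeq G/O(2)$ and $D\simeq\mathrm{pt}$.

Let $Z$ be a theory on $\Cob$ and $A=Z(S^1)$. The family over $D^\times$ gives a point
$$
\gamma_Z\in\Map(\one,A\otimes A)^{hO(2)},
$$
which is the copairing of $A$ with its symmetries.

\begin{definition}
A \emph{propagator} for $Z$ is a lift of $\gamma_Z$ to $\Map(\one,A\otimes A)^{hG}$.
\end{definition}

Any extension of $Z$ to $\Nod$ has a propagator, given by the family over $D$.

\subsection{The Nodal Extension Theorem}

\begin{theorem}[Nodal Extension Theorem]\label{thm:extension}
Let $Z:\Cob\to\cC$ be any theory. The map from the space of extensions of $Z$ to $\Nod$ to the space of propagators for $Z$ is an equivalence.
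\end{theorem}

The geometric input is that a curve with $k$ nodes has an essentially unique presentation as a smooth surface to which $k$ nodal annuli are glued. Write $x^k$ for the union of $k$ copies of $x$, and $G_k=G\wr\fS_k$.

\begin{lemma}\label{lem:plumbing}
Gluing in $N_{\tau_1},\dots,N_{\tau_k}$ induces an equivalence
$$
\big(\Cob(x^k,a)_+\wedge D^k/(D^k\setminus0)\big)_{hG_k}\longrightarrow\Nod_{\le k}(\emptyset,a)/\Nod_{\le k-1}(\emptyset,a),
$$
where the quotients are homotopy cofibers.
\end{lemma}

\begin{proof}
Let $Y_0$ be the quotient by $G_k$ of the stack of smooth framed surfaces from $x^k$ to $a$. Let $Y\to Y_0$ be the associated bundle with fiber $D^k$. The source of our map is the Thom space of this bundle.

By Lemmas~\ref{lem:cap} and~\ref{lem:thom}, the target is the Thom space of the normal bundle $\nu$ of $\fM_k=\fM_k(\emptyset,a)$. Gluing and capping define a map $Y\to\fM_{\le k}$, under which the preimage of $\fM_k$ is $Y_0$.

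The $\tau_i$ are smoothing parameters of the nodes. Hence, over any manifold mapping to $Y_0$, this map is transverse to $\fM_k$ and identifies the normal bundle of $Y_0$ with the pullback of $\nu$. By naturality in Lemma~\ref{lem:thom}, the map in the statement is the map of Thom spaces induced by $Y_0\to\fM_k$.

It remains to see that $Y_0\to\fM_k$ is a homotopy equivalence. By Lemma~\ref{lem:cap}, $\Cob(x^k,a)$ is the homotopy type of the stack of smooth closed curves with marked points and rays indexed by $a$, and with $k$ further ordered pairs of points and rays. The quotient by $G_k$ forgets the rays at these $2k$ points, the order within each pair and the order of the pairs. Normalization identifies the result with $\fM_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
By Lemma~\ref{lem:extend}, the space of extensions is $\Map_{\CAlg}(\cN,Z^\flat)$, where $\cN=\Sus\Nod(\emptyset,-)$.

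\smallskip
{\it Step~1. We construct the algebra which classifies propagators.}

For a $G$-space $X$ put
$$
E(X)=\big(\Sus X\otimes\Sus\Cob(x,-)\big)_{hG}\in\cU.
$$
A map $E(X)\to F$ in $\cU$ is a $G$-equivariant map $X\to\Omega^\infty F(x)$. The family $N_\tau$ therefore gives compatible maps $E(D^\times)\to\one$ and $E(D)\to\cN$. They induce a map of commutative algebras
\begin{equation}\label{eq:cell}
\cO=\one\otimes_{\Sym\,E(D^\times)}\Sym\,E(D)\longrightarrow\cN,
\end{equation}
where $\Sym$ is the free commutative algebra.

The space $\Map_{\CAlg}(\cO,Z^\flat)$ is the fiber of
$$
\Map(E(D),Z^\flat)\to\Map(E(D^\times),Z^\flat)
$$
over $\gamma_Z$. This is the space of propagators. So it is enough to prove that~\eqref{eq:cell} is an equivalence.

\smallskip
{\it Step~2. We filter both sides.}

The objects $\Sus\Nod_{\le k}(\emptyset,-)$, $k\ge0$, form a filtered commutative algebra with colimit $\cN$ and with $\one$ in degree $0$. Give $\one$ and $E(D^\times)$ the constant filtration. Filter $E(D)$ by $E(D^\times)$ in degree $0$ and by $E(D)$ in all degrees $\ge1$. The maps of Step~1 are filtered. Forming the pushout in filtered commutative algebras lifts~\eqref{eq:cell} to a filtered map.

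The colimit functor and the associated graded functor are symmetric monoidal and preserve colimits. Let $Q$ be the cofiber of $E(D^\times)\to E(D)$, placed in degree $1$. Then
$$
\gr\,\cO\simeq\one\otimes_{\Sym\,E(D^\times)}\Sym\big(E(D^\times)\oplus Q\big)\simeq\Sym\,Q.
$$

\smallskip
{\it Step~3. We compare the graded pieces.}

The map $\Sym^kQ\to\gr_k\cN$ is the $k$-fold product of $Q\to\gr_1\cN$. By the formula for the Day convolution of corepresentable functors,
$$
(\Sym^kQ)(a)\simeq\Sigma^\infty\big(\Cob(x^k,a)_+\wedge D^k/(D^k\setminus0)\big)_{hG_k}.
$$
The product on $\cN$ is disjoint union, and $\Cob$ acts on $\cN$ by gluing. So our map, evaluated at $a$, is the suspension spectrum of the map in Lemma~\ref{lem:plumbing}, and it is an equivalence.

Both filtrations start in degree $0$ and are exhaustive. Hence~\eqref{eq:cell} is an equivalence.
\end{proof}

\section{Labeled surfaces and the Splitting Theorem}\label{sec:splitting}

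Let $\Disk\to\Cob$ be the subcategory of cobordisms in which every component has genus $0$ and exactly one outgoing circle, and call this functor $j$. It is equivalent to the category of finite unions of oriented discs and embeddings. Symmetric monoidal functors on $\Disk$ are framed $E_2$-algebras. In particular, for any theory $Z$ on $\Cob$, the spectrum $\map(\one,A)$ is a framed $E_2$-ring.

An \emph{$I$-decomposition} of $Z$ is a family of orthogonal idempotents $(e_i)_{i\in I}$ of sum $1$ in $\pi_0\map(\one,A)$.

\begin{theorem}[Splitting Theorem]\label{thm:splitting}
The space of theories on $\Cob$ with an $I$-decomposition is equivalent to the space of families $(Z_i)_{i\in I}$ of theories on $\Cob$. Under this equivalence:
\begin{enumerate}
\item $Z(S^1)\simeq\bigoplus_iZ_i(S^1)$ equivariantly for rotations, and the unit of $Z_i(S^1)$ is $e_i$;
\item on the space of connected surfaces from $\emptyset$ to $a$, the operation $Z(\Sigma)$ is the sum of the operations $Z_i(\Sigma)$, equivariantly for the automorphisms of $a$.
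\end{enumerate}
\end{theorem}

\subsection{Inserting discs}
A split ring $B$ is in particular a framed $E_2$-algebra, that is, a functor $\Disk\to\Sp$. Its left Kan extension $j_!B$ is a commutative algebra in $\cU$.

\begin{lemma}\label{lem:discs}
Let $B$ be split.
\begin{enumerate}
\item The space $\Map_{\CAlg}(j_!B,Z^\flat)$ is discrete. It is the set of ring homomorphisms $\pi_0B\to\pi_0\map(\one,A)$.
\item There is an equivalence
$$
(j_!B)(a)\simeq\colim_{\Sigma\in\Cob(\emptyset,a)}B^{\otimes\pi_0\Sigma},
$$
natural in $B$ and equivariant for the automorphisms of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By adjunction, the space in question consists of lax symmetric monoidal transformations $B\to Z^\flat\circ j$. Consider the adjunction between $-\otimes\one:\Sp\to\cC$ and $\map(\one,-)$. It turns these into transformations $B\otimes\one\to Z\circ j$ of symmetric monoidal functors, that is, into maps of framed $E_2$-algebras $B\otimes\one\to A$. Using it once more, we get maps of framed $E_2$-rings $B\to\map(\one,A)$. Now apply Lemma~\ref{lem:etale}(1).

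(2) The spectrum $(j_!B)(a)$ is the colimit of $B^{\otimes d}$ over the category of pairs consisting of $d\in\Disk$ and a cobordism from $d$ to $a$. Capping the incoming circles with discs is a functor from this category to the space $\Cob(\emptyset,a)$. By isotopy extension, its fiber over $\Sigma$ is the category of finite unions of discs embedded in the interior of $\Sigma$.

The colimit over this fiber is the factorization homology $\int_\Sigma B$. Since $B$ is commutative, it equals $\Sigma\otimes B$ by~\cite[Proposition~5.1]{AF}. By Lemma~\ref{lem:etale}(2) it is $B^{\otimes\pi_0\Sigma}$.
\end{proof}

Taking $B=\bS^I$ and using Lemma~\ref{lem:extend}(1), we see that theories with an $I$-decomposition are colimit preserving symmetric monoidal functors out of
$$
\cK=\Mod_{j_!\bS^I}(\cU).
$$
We will identify $\cK$ with $\cU(\Cob^I)$. Here $\Cob^I$ is the product of $I$ copies of $\Cob$, which is also their coproduct as symmetric monoidal categories. Its objects are pairs $c=(a,\kappa)$ with $\kappa:\pi_0a\to I$. Its morphisms are cobordisms whose components are colored by $I$, compatibly with the colors of the boundary.

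\subsection{Labeled surfaces}
To construct a functor between the two categories we use an auxiliary one. Let $M=I\sqcup\{1,0\}$ be the commutative monoid with unit $1$ and absorbing element $0$, in which $i^2=i$ and $ii'=0$ for $i\ne i'$ in $I$. The ring $\Z[M]$ is spanned by idempotents, so $\bS[M]$ is split. There is a unique map of $E_\infty$-rings
$$
\bS[M]\to\bS^I
$$
which sends $0\in M$ to zero and $i$ to the $i$-th idempotent.

Let $\Cob_M$ be defined like $\Cob$, except that each connected component of a cobordism carries a label in $M$. Labels are multiplied when components are glued together. Using the label $1$ everywhere gives a functor $\Cob\to\Cob_M$, and forgetting labels gives a functor back.

\begin{lemma}\label{lem:labels}
We have $\cU(\Cob_M)\simeq\Mod_{j_!\bS[M]}(\cU)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extend}(2) we must identify the algebra $\Sus\Cob_M(\emptyset,-)$. The disjoint unions of labeled discs form a lax symmetric monoidal subfunctor of $\Cob_M(\emptyset,j(-))$. It has discrete values, and it is the algebra $M$. By adjunction we obtain a map
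$$
j_!\bS[M]\to\Sus\Cob_M(\emptyset,-).
$$
Over a surface $\Sigma$, it is the suspension spectrum of the map $\int_\Sigma M\to M^{\pi_0\Sigma}$ which multiplies the labels of the discs in each component. This is the map of Lemma~\ref{lem:etale}(2) for $B=\bS[M]$, hence an equivalence.
\end{proof}

\begin{lemma}\label{lem:colors}
There is a symmetric monoidal functor $\Phi:\Cob^I\to\cU(\Cob_M)$ with the following properties. The object $\Phi(a,\kappa)$ is the retract of $y_a$ cut out by the cylinder on $a$ with labels $\kappa$. A colored cobordism is sent to the same cobordism, with its colors as labels.
\end{lemma}

\begin{proof}
We work with presheaves of spaces on $\Cob_M$, and take suspension spectra at the end.

For $c=(a,\kappa)$ let $\epsilon_c$ be the cylinder on $a$ with labels $\kappa$. Let $h_c$ be the subpresheaf of $\Cob_M(-,a)$ consisting of those cobordisms in which every component that meets a circle of color $i$ has label $i$ or $0$. Composition with $\epsilon_c$ maps $\Cob_M(-,a)$ into $h_c$, and it is homotopic to the identity on each value of $h_c$. So $h_c$ is a retract of $\Cob_M(-,a)$, namely its sequential colimit under $\epsilon_c$.

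It follows that $h_c\otimes h_{c'}\simeq h_{c\sqcup c'}$. It also follows that $\Map(h_c,h_{c'})$ is the union of those components of $\Cob_M(a,a')$ on which the above condition on labels holds at both ends.

Fix $i\in I$. Let $\cJ_i$ be the subcategory whose objects are the $h_c$ with all circles of color $i$, and whose morphisms are the cobordisms with all labels equal to $i$. It is closed under composition and tensor product, and it contains all equivalences between its objects. So it is a symmetric monoidal subcategory.

Forgetting labels induces a symmetric monoidal functor on presheaves. It sends $\epsilon_c$ to the identity, and therefore $h_c$ to the presheaf represented by $a$. Its restriction $\cJ_i\to\Cob$ is essentially surjective, and it is an equivalence on mapping spaces by the description above.

Inverting this equivalence gives a symmetric monoidal functor $\Phi_i$ from $\Cob$ to presheaves. We let $\Phi$ be the tensor product of the $\Phi_i$.
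\end{proof}

\subsection{Proof of the Splitting Theorem}
Compose $\Phi$ with extension of scalars along $j_!\bS[M]\to j_!\bS^I$, using Lemma~\ref{lem:labels}. The result extends to a colimit preserving symmetric monoidal functor
$$
F:\cU(\Cob^I)\to\cK.
$$
We claim that $F$ is an equivalence.

The free modules $y_a\otimes j_!\bS^I$ are compact generators of $\cK$. The labeled cylinders act on them by the idempotents of $\bS^I$, which are orthogonal of sum $1$. Hence
\begin{equation}\label{eq:sum}
y_a\otimes j_!\bS^I\simeq\bigoplus_{\kappa:\pi_0a\to I}F(y_{(a,\kappa)}).
\end{equation}
So $F$ sends the compact generators $y_c$ to compact generators.

It remains to prove that $F$ is fully faithful on the $y_c$. These objects are closed under duals and tensor products. So it suffices to show that each map
\begin{equation}\label{eq:ff}
\map(\one,y_c)\to\map_\cK(\one,F(y_c))
\end{equation}
is an equivalence.

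Fix $a$ and take the sum of the maps~\eqref{eq:ff} over all $\kappa$. The source becomes the suspension spectrum of the space of surfaces from $\emptyset$ to $a$ with components colored by $I$. By~\eqref{eq:sum} and~\eqref{eq:yoneda}, the target becomes $(j_!\bS^I)(a)$. By Lemma~\ref{lem:colors} and the naturality in Lemma~\ref{lem:discs}(2), the sum is the colimit over $\Sigma\in\Cob(\emptyset,a)$ of the maps
\begin{equation}\label{eq:fiber}
\bS[I^{\pi_0\Sigma}]\longrightarrow\bS[M]^{\otimes\pi_0\Sigma}\longrightarrow(\bS^I)^{\otimes\pi_0\Sigma}.
\end{equation}
The composite sends a coloring to the corresponding tensor product of idempotents. These products form a basis, so~\eqref{eq:fiber} is an equivalence. Thus the sum of the maps~\eqref{eq:ff} is an equivalence, and so is each of them. This proves the claim.

A theory on $\Cob^I$ is a family of theories on $\Cob$, so the first assertion of the theorem follows. Property (1) is~\eqref{eq:sum} for $a=S^1$.

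For (2), restrict~\eqref{eq:fiber} to connected surfaces, where it is a map of constant local systems. The operation $Z(\Sigma)$ is given by the constant section $1\in\bS^I$, and $Z_i(\Sigma)$ by the $i$-th idempotent. The former is the sum of the latter. \qed

\section{Proof of the main theorem}\label{sec:proof}

From now on $\cC=\Mod_R$.

\subsection{Smooth theories of rank one}
We use the theorem of Galatius, Madsen, Tillmann and Weiss~\cite{GMTW}, together with its compatibility with infinite loop structures~\cite{Ng}. It states that the classifying space $B\Cob$ is equivalent to $\Omega^{\infty-1}MTSO(2)$ as an infinite loop space. The induced map $\Cob(\emptyset,\emptyset)\to\Omega^\infty MTSO(2)$ is the Madsen-Tillmann map. Since $B\Cob$ is connected, its associated connective spectrum is $\Sigma\MM$.

\begin{lemma}\label{lem:rankone}
The space of smooth theories over $R$ whose unit $R\to Z(S^1)$ is an equivalence is $\Map(\MM,\gl R)$. The theory attached to $\zeta$ evaluates on closed surfaces as the composite of $\zeta$ with the Madsen-Tillmann map.
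\end{lemma}

\begin{proof}
In the homotopy category, $Z(S^1)$ is a commutative Frobenius algebra. If the unit is invertible, so is the product. The pairing is nondegenerate, so the counit is invertible, and then so is the coproduct. These four cobordisms generate the homotopy category of $\Cob$. Hence $Z$ takes values in the Picard groupoid of $R$. Conversely, a theory with values in the Picard groupoid has invertible unit.

Such theories are maps of infinite loop spaces from $B\Cob$ to the Picard groupoid, that is, maps of spectra $\Sigma\MM\to\mathrm{pic}\,R$. These are the same as maps $\MM\to\gl R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By the Splitting Theorem, a semisimple smooth theory with labels in $I$ is a family $(Z_i)$ of smooth theories with invertible units. By Lemma~\ref{lem:rankone}, the space of these is $\Map(\MM,\gl R)^I$. By the Nodal Extension Theorem, $\mathrm{SS}_I(R)$ is the homotopy pullback of
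$$
\Map(\MM,\gl R)^I\xrightarrow{\ \gamma_Z\ }\Omega^\infty(A\otimes A)^{hO(2)}\longleftarrow\Omega^\infty(A\otimes A)^{hG},
$$
where $A$ depends on the point of the left hand space.

The disc from $S^1$ to $\emptyset$ is invariant under rotations. So the counit is an equivariant equivalence $Z_i(S^1)\simeq R$, where $R$ has the trivial action. By Theorem~\ref{thm:splitting}(1) we obtain an equivariant equivalence
\begin{equation}\label{eq:trivial}
A\simeq R^I,
\end{equation}
natural in the theory. It identifies $A\otimes A$ with $R^{I\times I}$, on which $G$ acts through transposition.

The annulus is connected. By Theorem~\ref{thm:splitting}(2), $\gamma_Z$ is therefore the diagonal matrix with entries $\gamma_{Z_i}$. Under~\eqref{eq:trivial}, the entry $\gamma_{Z_i}$ is the value of $Z_i$ on the annulus capped by two discs. This is the sphere with its action of $O(2)\subset SO(3)$, so the value is $\zeta_i(S^2)$. \qed

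\begin{remark}\label{rmk:entries}
Let $T=S^1\times S^1$, and let $T_0\subset T$ be the antidiagonal circle. Separating the diagonal from the other entries, a propagator consists of:
\begin{itemize}
\item for each $i$, an extension of $\zeta_i(S^2):BO(2)\to\Omega^\infty R$ to $BG$;
\item for each unordered pair $i\ne i'$, a map $BT\to\Omega^\infty R$ with a nullhomotopy of its restriction to $BT_0$.
\end{itemize}
If $R$ is complex oriented, the Thom isomorphism shows that the classes of the second kind are the multiples of $\psi+_F\psi'$, where $F$ is the formal group law. This expression replaces the denominator $\psi+\psi'$ in Givental's edge term.
\end{remark}

\subsection{Cohomological field theories}\label{sec:cohft}
Call a framed nodal surface \emph{stable} if the normalization of each rational component without boundary has at least three preimages of nodes. Contracting the other rational components without boundary gives the stabilization. There are two exceptions, for which we adopt the usual conventions. A closed connected curve of arithmetic genus $0$ is replaced by a point. One of arithmetic genus $1$ is replaced by its Jacobian, viewed as a point of $\Mbar_{1,1}$.

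Stabilization is compatible with gluing. It defines a category $\overline{\Nod}$ and a symmetric monoidal functor $\Nod\to\overline{\Nod}$. A \emph{Deligne-Mumford field theory} is a theory on $\overline{\Nod}$.

Attaching a standard disc by a node at each marked point gives the funnel map of~\cite{OV},
$$
\Mbar_{g,n}\to\Nod\big((S^1)^{\sqcup n},\emptyset\big).
$$
Its image consists of stable surfaces. The \emph{classes} of a Deligne-Mumford field theory are its values on these families. In the semisimple case they lie in $R^0(\Mbar_{g,n})\otimes_{\pi_0R}(V^*)^{\otimes n}$, where $V=\pi_0A$.

\begin{definition}
A \emph{Givental datum} over $R$ consists of maps $\zeta_i:\MM\to\gl R$, a map $\rho:BS^1\to GL_I(R)$, a symmetric tensor $\eta^{-1}\in\Omega^\infty(R^{I\times I})^{h\Z/2}$, and a homotopy
$$
(\rho\otimes\rho)\,\eta^{-1}\simeq\mathrm{diag}\big(\zeta_i(S^2)\big)\qquad\text{in }\Omega^\infty(R^{I\times I})^{hO(2)}.
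$$
\end{definition}

The homotopy is the coherent form of the symplectic condition on an $R$-matrix. Restricting it to a point shows that $\eta^{-1}$ is nondegenerate.

\begin{proof}[Proof of Corollary~\ref{cor:cohft}]
(1) The funnel map factors through $\Nod$. So the classes depend only on the restriction of the theory to $\Nod$, which is determined by $(\zeta_i)$ and $P$ by Theorem~\ref{thm:main}.

(2) The tensor $P=(\rho\otimes\rho)\eta^{-1}$ is a homotopy fixed point for $G$, and the given homotopy makes it a propagator. Let $Z$ be the nodal theory provided by Theorem~\ref{thm:main}.

Its operations with $n$ inputs and no output are equivariant for rotations and permutations of the inputs. By Lemma~\ref{lem:cap}, the homotopy quotient of the space of these surfaces by rotations is the stack of nodal curves with $n$ marked points. Using~\eqref{eq:trivial} and restricting to stable curves, we obtain $\fS_n$-invariant classes
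$$
Z_{g,n}\in R^0(\Mbar_{g,n})\otimes(V^*)^{\otimes n}.
$$
Let $L_1,\dots,L_n$ be the circle bundles of tangent rays at the marked points, and put
$$
\Omega_{g,n}=Z_{g,n}\circ\big(\rho(L_1)\otimes\dots\otimes\rho(L_n)\big).
$$

A curve with a distinguished node is the composite of $N_0$ with a surface having two more inputs. Hence the pullback of $Z_{g,n}$ along a gluing map, separating or not, is obtained from the classes of the normalization by contraction with $P(L,L')$. Here $L$ and $L'$ belong to the two branches of the node. Since $P(L,L')=(\rho(L)\otimes\rho(L'))\eta^{-1}$, the classes $\Omega_{g,n}$ satisfy both gluing axioms of a CohFT with respect to $\eta^{-1}$.
\end{proof}

\subsection{Characteristic zero}
Let $k$ be a commutative $\Q$-algebra, and let $R$ be the $E_\infty$-ring of the graded algebra $k[u^{\pm1}]$, $|u|=2$. We suppress $u$ from the notation.

\begin{proposition}\label{prop:rational}
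The set $\pi_0\mathrm{SS}_I(R)$ is in bijection with the set of the following data: elements $\theta_i\in k^\times$ and $a_{ij}\in k$ for $i\in I$, $j\ge1$, and a matrix $P(\psi,\psi')$ over $k[[\psi,\psi']]$ such that
$$
P(\psi,\psi')=P(\psi',\psi)^T,\qquad P(\psi,-\psi)=\mathrm{diag}\Big(\theta_i\exp\sum_{j\ge1}2a_{i,2j}\,\psi^{2j}\Big).
$$
Two such theories with the same cohomology classes on all families are equivalent.
\end{proposition}

\begin{proof}
The higher homotopy groups of $\gl R$ are rational, so $\gl R$ is the product of $Hk^\times$ and of the $\Sigma^{2j}Hk$, $j\ge1$. We have $\pi_0\MM=\Z$, detected by half the Euler characteristic. The rational cohomology of $\MM$ in positive degrees has basis $\kappa_j$, $j\ge1$. So the components of $\Map(\MM,\gl R)$ are simply connected, and they are indexed by the expressions
$$
\zeta=\theta^{\chi/2}\exp\sum_j a_j\kappa_j.
$$
On the sphere bundle, $\kappa_j=\psi^j+(-\psi)^j$.

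The cohomology of $BO(2)$ with coefficients in $R^{I\times I}$ vanishes in odd degrees. So the components of the upper right corner in Theorem~\ref{thm:main} that lie over a given component of the lower right corner are exactly the components of the corresponding fiber. This gives the description of $\pi_0$.

Finally, $P$ is the class of the theory on the family $N_0$. The $\theta_i$ and $a_{ij}$ can be read from its classes on smooth surfaces of large genus with one boundary circle, because the $\kappa_j$ are stably independent~\cite{MW}.
\end{proof}

\subsection{Stable classes and the prime $2$}

\begin{lemma}\label{lem:half}
If $2$ is invertible in $\pi_0R$, every semisimple smooth theory over $R$ extends to a nodal theory.
\end{lemma}

\begin{proof}
Define $G\to O(2)$ by sending $(\alpha,\beta)$ to $\alpha\beta^{-1}$ and the exchange to a reflection. Its restriction to $O(2)\subset G$ is surjective with kernel $\Z/2$. So the composite $BO(2)\to BG\to BO(2)$ is an isomorphism in $R$-cohomology, and every map $BO(2)\to\Omega^\infty R$ extends to $BG$. By Remark~\ref{rmk:entries} this gives the diagonal entries of a propagator. We take the other entries to be zero.
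\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
(1) Let $R=\bS[\frac12]\otimes\Sus\Omega^\infty\MM$, and let $\zeta:\MM\to\gl R$ be the tautological map. By Lemma~\ref{lem:half}, the corresponding smooth theory extends to $\Nod$. Evaluating on stable curves gives a map $\Sus\Mbar_g\to R$. Its restriction to $\cM_g$ is induced by the Madsen-Tillmann map.

We have $H^*(R;\Lambda)=H^*(\Omega^\infty\MM;\Lambda)$. So the Madsen-Tillmann map in cohomology factors as
$$
H^*(\Omega^\infty\MM;\Lambda)\to H^*(\Mbar_g;\Lambda)\to H^*(\cM_g;\Lambda).
$$
Consider the summand which corresponds to the component of $\Omega^\infty\MM$ containing the image of $\cM_g$. On this summand the composite is an isomorphism in degrees $d\le(2g-2)/3$, by the Madsen-Weiss theorem~\cite{MW} and homological stability~\cite{Wahl}.

\smallskip
(2) We first define a class on $\cM_g$, and then we test it near one nodal curve.

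\smallskip
{\it Step~1. The class.}
Let $E\to X$ be a finite cover, and $X'\to X$ the cover formed by the $4$-element subsets of its fibers. The real functions of sum zero on such a subset form a bundle $W\to X'$ of rank $3$. Let $c(E)\in H^3(X;\F_2)$ be the transfer of $w_3(W)$. This is one of the classes of~\cite{GSS}.

If $E=E_1\sqcup E_2$, then $W$ has a nowhere vanishing section over the subsets which meet both $E_1$ and $E_2$. Hence $c(E)=c(E_1)+c(E_2)$. By the Barratt-Priddy-Quillen theorem, $c$ extends to an additive class in $H^3(\Omega^\infty\bS;\F_2)$.

Pull it back along the Becker-Gottlieb transfer $\cM_g\to\Omega^\infty\bS$ of the universal curve. We obtain a class $c\in H^3(\cM_g;\F_2)$.

\smallskip
{\it Step~2. The curve.}
Write $g=8h$. Let $C$ be a $\Z/4$-cover of a curve of genus $h$, totally ramified over two points and unramified elsewhere. It has genus $4h$. Glue two copies of $C$ at one of the two fixed points. The result is a stable curve $C_0$ of genus $g$.

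The group $K=\Z/4\times\Z/2$ acts on $C_0$, the first factor diagonally and the second by exchanging the two copies. In linearizing coordinates at the node, the generators act by $(z,w)\mapsto(iz,iw)$ and $(z,w)\mapsto(w,z)$. The subgroup $K_0=\Z/2\times\Z/2$ preserves $zw$, so it acts on the smoothings $C_\tau$ given by $zw=\tau$.

Letting $\tau\to0$, we see that the map $BK_0\to\cM_g\to\Mbar_g$ defined by $C_\tau$ factors through $BK$ up to homotopy.

\smallskip
{\it Step~3. The computation.}
Write $H^*(BK_0;\F_2)=\F_2[s,t]$, with $s$ dual to the rotation and $t$ dual to the exchange. The image of $H^*(BK;\F_2)$ is $\F_2[s^2,t]$. If $c$ extended to $\Mbar_g$, its pullback to $BK_0$ would lie in this subring.

Each of the three subgroups $H_1,H_2,H_3$ of order two in $K_0$ has exactly two fixed points on $C_\tau$. For the rotation these are the remaining ramification points. For the other two they are the solutions of $z=\pm w$ on the neck. No point is fixed by all of $K_0$. So the equivariant Euler characteristic of $C_\tau$ in the Burnside ring is
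$$
[K_0/H_1]+[K_0/H_2]+[K_0/H_3]+m[K_0],\qquad 6+4m=2-16h.
$$
Thus $m=-1-4h$ is odd.

The Becker-Gottlieb transfer over $BK_0$ is the virtual cover associated with this element of the Burnside ring, see~\cite{BM}. The class $c$ vanishes on double covers. On the regular cover, $W$ is the sum of the three nontrivial characters. Therefore $c$ pulls back to
$$
m\,st(s+t)=s^2t+st^2,
$$
which does not lie in $\F_2[s^2,t]$.
\end{proof}

\begin{remark}
Take $R=H\F_2\otimes\Sus\Omega^\infty\MM$. The tautological smooth theory of rank one over $R$ has no nodal extension. Indeed, the Becker-Gottlieb transfer factors through the Madsen-Tillmann map, so that $c$ comes from $\Omega^\infty\MM$. An extension of the theory would extend $c$ to $\Mbar_g$, by the argument for part (1). The hypothesis of Lemma~\ref{lem:half} therefore cannot be dropped.
\end{remark}

\end{document}
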